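\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}

\title{Large Cubes in the Randomly Coloured Boolean Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We colour each element of the Boolean lattice $Q_N$ red or blue, independently and uniformly, and ask how large $N$ must be for a monochromatic copy of the poset $Q_n$ to appear. Axenovich and Walzer proved that dimension $O(n\log n)$ is enough. We show that the threshold is $N=n\log_2\log_2 n+O(n)$, for both induced and weak copies, and for induced copies we locate it in a window of length $(1+o(1))n$. More generally, for a random subset of $Q_N$ of any density $p\le 1/2$, the threshold is asymptotic to $n\log_2(p^{-1}\log n)$. The proof combines a reduction to last-passage percolation on the hypercube with a container lemma for monotone maps between Boolean lattices.
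\end{abstract}

\section{Introduction}

The \emph{Boolean lattice}, or \emph{cube}, $Q_N$ consists of the subsets of $[N]=\{1,\dots,N\}$, ordered by inclusion. A \emph{copy} of $Q_n$ in $Q_N$ is the image of a map $\varphi\colon Q_n\to Q_N$ such that $X\subseteq Y$ if and only if $\varphi(X)\subseteq\varphi(Y)$. If we only require that $\varphi$ is injective and that $X\subseteq Y$ implies $\varphi(X)\subseteq\varphi(Y)$, then the image is a \emph{weak copy}. Every finite poset embeds in a cube, and in the Ramsey theory of posets cubes take the place of complete graphs.

Axenovich and Walzer~\cite{AW} studied the least $N=R(Q_n,Q_n)$ for which every red--blue colouring of $Q_N$ has a monochromatic copy of $Q_n$, and proved that $2n\le R(Q_n,Q_n)\le n^2+2n$. The lower bound was raised to $2n+1$ by Cox and Stolee~\cite{CS} and by Bohman and Peng~\cite{BP}, and to $2.02n$ for large $n$ by Winter~\cite{W}. The lower-order terms of the upper bound were improved in~\cite{LT,AWi}. Axenovich and Walzer also considered a uniformly random colouring. They showed that it contains a monochromatic copy of $Q_n$ with high probability\footnote{That is, with probability $1-o(1)$ as $n\to\infty$. We abbreviate this to \emph{w.h.p.}} once $N$ is a suitable constant multiple of $n\log n$.

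Each colour class of a random colouring is distributed as $\cP(N,1/2)$, where $\cP(N,p)$ denotes the random subset of $Q_N$ that contains each element independently with probability $p$. This model goes back to R\'enyi~\cite{R}. Its longest chains were studied in~\cite{KKO}, and its largest antichains in~\cite{BMT,CM}. Kreuter~\cite{Kr} found the appearance threshold of a fixed distributive lattice as a sublattice, and Falgas-Ravry, Markstr\"om, Treglown and Zhao~\cite{FMTZ} found that of an arbitrary fixed poset. These last two results do not apply when the poset grows with $N$.

In this paper we determine the size of the largest monochromatic cube in a random colouring. This is the counterpart for posets of the clique number of a random graph. There are two natural guesses for the threshold. The first comes from the expected number of copies. Write $N=n+m$, and identify $Q_N$ with $Q_n\times Q_m$. Every monotone map $f\colon Q_n\to Q_m$ gives a copy $\{(X,f(X)):X\in Q_n\}$. Since $f$ may be arbitrary on the middle level, there are at least $2^{m\binom{n}{\lfloor n/2\rfloor}}$ copies, each of which is blue with probability $2^{-2^n}$. Thus the expected number of blue copies tends to infinity already for $N\ge n+2\sqrt n$. The second guess comes from the worst element. If each level of $Q_n$ gets its own $b$ coordinates, then each $X$ has $2^b$ possible images. All $2^n$ elements have a blue option only when $2^b$ is at least about $n$, which suggests that $n\log n$ is the correct order. To our knowledge, nothing was known beyond the upper bound of~\cite{AW} and lower bounds linear in $n$. Theorem~\ref{thm:colouring} shows that the answer lies strictly between the two guesses, at $n\log_2\log_2 n$.

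Our embedding uses the product form and the bottom-up scheme of~\cite{AW}. We analyse it by a union bound over maximal chains, as in oriented first-passage percolation on the hypercube~\cite{FP}. The lower bound uses the \emph{container method}, which originates in work of Kleitman~\cite{K} and of Kleitman and Winston~\cite{KW} and was applied to $\cP(N,p)$ in~\cite{BMT,CM}. The idea of finding a crude approximation first and then refining it greedily is due to Sapozhenko~\cite{S}. The new ingredient is a container lemma that treats all coordinates of a monotone map at once and loses only a factor $1+o(1)$ in dimension.

\subsection{Notation}

We write $\lg$ for the logarithm to base $2$, and $[0]=\emptyset$. The \emph{level} $V_i$ is the set of $i$-element subsets of $[n]$. We write $X\lessdot Y$ if $X\subset Y$ and $|Y|=|X|+1$. A map $f\colon Q_n\to Q_m$ is \emph{monotone} if $X\subseteq Y$ implies $f(X)\subseteq f(Y)$. For a set-valued map $h$ defined on $V_i$, its mean size is
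\[
\avg{h}{i}=\frac1{|V_i|}\sum_{X\in V_i}|h(X)|.
\]
For $A\subseteq B$, the \emph{interval} $[A,B]$ is $\{S:A\subseteq S\subseteq B\}$. It has \emph{dimension} $|B\setminus A|$ and $2^{|B\setminus A|}$ elements.

All asymptotic notation refers to $n\to\infty$, and both $N$ and $p$ may depend on $n$. We put
\[
\lambda=\frac{\ln n}{-\ln(1-p)}\qquad\text{and}\qquad \beta=\lg\lambda .
\]
A given family of $s$ sets is then disjoint from $\cP(N,p)$ with probability
\begin{equation}\label{eq:miss}
(1-p)^s=n^{-s/\lambda}.
\end{equation}
We always assume that $0<p\le1-n^{-1/2}$, which means that $\beta\ge1$. For $p=1/2$ we have $\beta=\lg\lg n$.

\subsection{Main results}

\begin{theorem}\label{thm:colouring}
Fix $\varepsilon>0$, and colour the elements of $Q_N$ red or blue, independently and uniformly.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $N\ge(\lg\lg n+2+\varepsilon)n$, then w.h.p.\ each colour contains a copy of $Q_n$.
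\item If $N\le(\lg\lg n+1-\varepsilon)n$, then w.h.p.\ neither colour contains a copy of $Q_n$.
\item If $N\le(\lg\lg n-1-\varepsilon)n$, then w.h.p.\ neither colour contains a weak copy of $Q_n$.
\end{enumerate}
\end{theorem}

Let $D_N$ be the largest $n$ for which the random colouring of $Q_N$ has a monochromatic copy of $Q_n$. Theorem~\ref{thm:colouring} says that, with probability tending to one,
\[
\frac{N}{\lg\lg N+2+\varepsilon}\le D_N\le\frac{N}{\lg\lg N+1-\varepsilon}.
\]
Parts (ii) and (iii) also give the lower bound $n\lg\lg n-O(n)$ for $R(Q_n,Q_n)$ and for its weak version. Our subject is the typical colouring, and we do not try to optimise this consequence over other colourings.

Theorem~\ref{thm:colouring} follows from a result for general densities.

\begin{theorem}\label{thm:main}
Fix $0<\varepsilon\le1/2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $N\ge(\beta+2+\varepsilon)(n+1)$, then w.h.p.\ $\cP(N,p)$ contains a copy of $Q_n$.
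\item If $\beta=n^{o(1)}$ and $N\le(\lceil\beta-\varepsilon\rceil+1-\varepsilon)n$, then w.h.p.\ it contains no copy of $Q_n$.
\item If $\lambda=n^{o(1)}$ and $N\le(\lceil\beta-\varepsilon\rceil-1-\varepsilon)n$, then w.h.p.\ it contains no weak copy of $Q_n$.
\item If $\beta\to\infty$ and $N\le(1-\varepsilon)\beta n$, then w.h.p.\ it contains no weak copy of $Q_n$.
\end{enumerate}
\end{theorem}

For $p\le1/2$ we have $\beta=\lg(p^{-1}\ln n)+O(1)$. By (i) and (iv), the threshold for both kinds of copies is therefore
\[
N=(1+o(1))\,n\lg\frac{\ln n}{p},
\]
however fast $p$ tends to zero.

We do not determine the coefficient of $n$ in the second-order term for every $n$. However, the constant $2$ in Theorem~\ref{thm:colouring}(i) cannot be lowered. Indeed, if the fractional part of $\lg\lg n$ lies in $(\varepsilon,2\varepsilon)$, then Theorem~\ref{thm:main}(ii) excludes monochromatic copies for all $N\le(\lg\lg n+2-3\varepsilon)n$.

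\subsection{Proof overview}

We begin with an observation from~\cite{AW}: every copy has the product form described above. Let $\varphi$ define a copy, and for $a\in[n]$ choose $j_a\in\varphi(\{a\})\setminus\varphi([n]\setminus\{a\})$. By monotonicity, $j_a\in\varphi(X)$ if and only if $a\in X$. In particular the $j_a$ are distinct. So after one of at most $N^n$ relabellings of the coordinates,
\begin{equation}\label{eq:product}
\varphi(X)=(X,f(X))\qquad\text{for a monotone map } f\colon Q_n\to Q_{N-n}.
\end{equation}

To find a copy, we choose the values $f(X)$ from the bottom up. By spending $k$ new coordinates, an element $X$ can search an interval of $2^k$ sets. The total number of coordinates used is the largest amount spent along a maximal chain. There are $n!$ such chains, so the worst chain can meet an event of probability about $1/n$ at every step. By~\eqref{eq:miss}, this corresponds to an empty interval of dimension $\beta$. In Section~\ref{sec:greedy} we turn this into a proof of the following lemma.

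\begin{lemma}\label{lem:greedy}
Fix $\varepsilon>0$, and let $m\ge(\beta+1+\varepsilon)(n+1)$. Then w.h.p.\ there is a monotone map $f\colon Q_n\to Q_m$ such that $(X,f(X))\in\cP(n+m,p)$ for all $X\in Q_n$.
\end{lemma}

For the lower bound we must rule out all monotone maps, including those that bear no resemblance to a level-by-level construction. A \emph{container} at level $i$ in $Q_m$ is a family $C=(C(X))_{X\in V_i}$ of intervals of $Q_m$. Its \emph{width} is the average dimension of these intervals. It \emph{captures} $f$ if $f(X)\in C(X)$ for all $X\in V_i$. The next lemma, proved in Section~\ref{sec:containers}, is the main step. It says that on some level, $f$ is confined to intervals of average dimension about $m/n$, and that these intervals can be described with very little information.

\begin{lemma}\label{lem:containers}
Let $b\ge1/2$, $m\le bn$, $0<\eta\le1/50$ and $\eta^2n\ge2$. Let $I$ be the set of integers in $[\eta n,(1-\eta)n]$. For each $i\in I$ there is a family $\cC_i$ of containers at level $i$ in $Q_m$, all of width at most $(1+10\eta)b$, with
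\[
|\cC_i|\le\exp\left(\frac{10\,b\ln n}{\eta^4n}\,|V_i|\right),
\]
such that every monotone map $f\colon Q_n\to Q_m$ is captured by a member of $\bigcup_{i\in I}\cC_i$.
\end{lemma}

Once the container is fixed, the elements of $V_i$ search for their images independently. An interval of dimension less than $\beta-\varepsilon$ misses $\cP(N,p)$ with probability much larger than $1/n$, and this outweighs the number of containers. For weak copies the intervals may overlap, and we use injectivity in place of independence. The following estimates are proved in Section~\ref{sec:fixed}.

\begin{lemma}\label{lem:fixed}
Let $C$ be a container at level $i$ in $Q_m$, of width $w$. Define the events
\begin{align*}
\mathcal E_C&=\{\text{each $X\in V_i$ has some $A_X\in C(X)$ with $(X,A_X)\in\cP(n+m,p)$}\},\\
\mathcal W_C&=\{\text{there are distinct sets $A_X\in C(X)\cap\cP(m,p)$, for $X\in V_i$}\}.
\end{align*}
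Then $\P(\mathcal W_C)\le(2^wp)^{|V_i|}$. If moreover $w\le k-\gamma$ for an integer $k\ge1$ and some $\gamma>0$, then, with $\delta=(1-p)^{2^{k-1}}$,
\[
\P(\mathcal E_C)\le\exp\left(-\frac{\gamma\delta}{k}|V_i|\right)
\qquad\text{and}\qquad
\P(\mathcal W_C)\le\exp\left(-\frac{\gamma\delta^2}{k2^k}|V_i|\right).
\]
\end{lemma}

We now deduce both theorems from these three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Lemma~\ref{lem:greedy} with $m=N-n$. For the other parts we may assume that $N\ge n$, since otherwise there is no injection from $Q_n$ to $Q_N$. The hypotheses of Lemma~\ref{lem:containers} imply $\eta n\ge100$, so whenever we apply it we have $|V_i|\ge\binom n{100}$ for all $i\in I$. Put $\theta=2^{-\varepsilon}<1$.

For (ii), let $k=\lceil\beta-\varepsilon\rceil\ge1$, and apply Lemma~\ref{lem:containers} with $m=N-n$ and
\begin{equation}\label{eq:parameters}
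b=k-\varepsilon,\qquad\eta=\frac{\varepsilon}{50k}.
\end{equation}
Since $k=n^{o(1)}$, its hypotheses hold for large $n$, and $|\cC_i|\le\exp(n^{-1+o(1)}|V_i|)$. Each container has width at most $k-\varepsilon/2$. As $k-1<\beta-\varepsilon$, equation~\eqref{eq:miss} gives $\delta\ge n^{-\theta}$. By~\eqref{eq:product} and Lemma~\ref{lem:fixed}, a copy exists with probability at most
\[
N^n\sum_{i\in I}\sum_{C\in\cC_i}\P(\mathcal E_C)
\le N^n\sum_{i\in I}\exp\left(\big(n^{-1+o(1)}-n^{-\theta-o(1)}\big)|V_i|\right)=o(1).
\]
In the last step we used $N\le n^2$ and $|V_i|\ge\binom n{100}$.

For (iii), let $k=\lceil\beta-\varepsilon\rceil-1$. Since $n\le N\le(k-\varepsilon)n$, we have $k\ge2$. Apply Lemma~\ref{lem:containers} with $m=N$ and the parameters~\eqref{eq:parameters}. A weak copy is the image of an injective monotone map, so its existence implies $\mathcal W_C$ for one of the containers. Now $k-1<\beta-1-\varepsilon$, which gives $\delta^2\ge n^{-\theta}$ and $2^k\le\lambda=n^{o(1)}$. Hence $\P(\mathcal W_C)\le\exp(-n^{-\theta-o(1)}|V_i|)$, and the same union bound applies.

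For (iv), by passing to subsequences we may assume that $p\ge e^{-\sqrt{\ln n}}$ holds either for all $n$ or for none. In the first case $\lambda\le p^{-1}\ln n=n^{o(1)}$. Also $(1-\varepsilon)\beta\le\beta-2$ for large $n$, so (iii) applies. In the second case
\[
\beta\le\lg(1/p)+\lg\ln n=(1+o(1))\lg(1/p).
\]
We may then apply Lemma~\ref{lem:containers} with $m=N$, $b=(1-\varepsilon/2)\lg(1/p)$ and $\eta=\varepsilon/50$. The containers have width at most $(1-\varepsilon/4)\lg(1/p)$, so $\P(\mathcal W_C)\le p^{\varepsilon|V_i|/4}$. Since $|\cC_i|\le p^{-o(|V_i|)}$, a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colouring}]
We may assume that $\varepsilon\le1$. Apply Theorem~\ref{thm:main}(i)--(iii) to each colour class, with $p=1/2$ and with $\varepsilon/2$ in place of $\varepsilon$. It remains to note that $(\beta+2+\varepsilon/2)(n+1)\le(\beta+2+\varepsilon)n$ for large $n$, and that $\lceil\beta-\varepsilon/2\rceil-\varepsilon/2\ge\beta-\varepsilon$.
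\end{proof}

\section{The greedy embedding}\label{sec:greedy}

It is convenient to have an unlimited supply of coordinates. For each $X\in Q_n$ and each finite set $A$ of positive integers, declare the pair $(X,A)$ \emph{open} with probability $p$, independently. The open pairs with $A\subseteq[m]$ form $\cP(n+m,p)$.

We process the elements $X\in Q_n$ in a fixed order of nondecreasing size. Put $s(\emptyset)=0$, and $s(X)=\max_{Y\lessdot X}t(Y)$ for $X\ne\emptyset$. Let $g(X)$ be the least $k\ge0$ for which there is an open pair $(X,A)$ with
\[
[s(X)]\subseteq A\subseteq[s(X)+k].
\]
Such a $k$ exists almost surely. Let $f(X)$ be one such set $A$, and put $t(X)=s(X)+g(X)$.

\begin{lemma}\label{lem:lpp}
The variables $g(X)$ are independent, and $\P(g(X)\ge k)=n^{-2^{k-1}/\lambda}$ for every integer $k\ge1$. The map $f$ is monotone, and its values are subsets of $[T]$, where
\[
T=\max_{\emptyset=X_0\lessdot\dots\lessdot X_n=[n]}\ \sum_{i=0}^n g(X_i).
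\]
\end{lemma}

\begin{proof}
Condition on the states of all pairs $(Y,A)$ with $Y$ earlier than $X$. This determines $s(X)$ and all earlier values of $g$. The event $g(X)\ge k$ then says that $2^{k-1}$ specified pairs $(X,A)$ all fail to be open. By~\eqref{eq:miss}, its conditional probability is $n^{-2^{k-1}/\lambda}$, whatever the conditioning. This proves the first claim.

If $Y\lessdot X$, then $f(Y)\subseteq[t(Y)]\subseteq[s(X)]\subseteq f(X)$, so $f$ is monotone. Finally, $f([n])\subseteq[t([n])]$, and the recursion for $t$ gives $t([n])=T$.
\end{proof}

Thus $T$ is a last-passage time on the oriented hypercube with i.i.d.\ vertex weights.

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
It suffices to show that $T\le(\beta+1+\varepsilon)(n+1)$ w.h.p. Let $\xi(X)=2^{g(X)-1}/\lambda$ if $g(X)\ge1$, and $\xi(X)=0$ otherwise. Then
\begin{equation}\label{eq:tangent}
g(X)\le\beta+1+\frac{\xi(X)-1}{\ln2}.
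\end{equation}
For $g(X)\ge1$ this is the inequality $\ln\xi\le\xi-1$, and for $g(X)=0$ it holds because $\beta\ge1$.

By Lemma~\ref{lem:lpp}, $\P(\xi(X)\ge x)\le n^{-x}$ for all $x\ge0$. So $\xi(X)\ln n$ is stochastically dominated by an exponential variable of rate $1$, and
\[
\E\left[(n/e)^{\xi(X)}\right]=\E\left[\exp\left(\Big(1-\frac1{\ln n}\Big)\xi(X)\ln n\right)\right]\le\ln n.
\]
Put $\gamma=\varepsilon\ln2$. If $T>(\beta+1+\varepsilon)(n+1)$, then by~\eqref{eq:tangent} some maximal chain has $\sum_i\xi(X_i)>(1+\gamma)(n+1)$. By Markov's inequality and a union bound over the chains, this has probability at most
\[
n!\left((e/n)^{1+\gamma}\ln n\right)^{n+1}\le\left(e^{1+\gamma}n^{-\gamma}\ln n\right)^{n+1}=o(1).\qedhere
\]
\end{proof}

\section{Containers for monotone maps}\label{sec:containers}

In this section we prove Lemma~\ref{lem:containers}, and $b,m,\eta,I$ are as in its statement. For a monotone map $f\colon Q_n\to Q_m$ and $i\in I$, put
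\[
\Delta_i(f)=\avg{f}{i+2}-\avg{f}{i-2}.
\]
The sequence $\avg fi$ is nondecreasing and lies in $[0,m]$, so
\begin{equation}\label{eq:sumDelta}
\sum_{i\in I}\Delta_i(f)\le4m\le4bn.
\end{equation}

There are three steps. First, we record $f$ on a sparse subset of $V_{i-2}\cup V_{i+2}$, which gives a container of width at most $\Delta_i(f)$. This is typically four times too wide. Second, we refine it, so that the upper bounds on level $i$ are almost contained in the lower bounds on level $i+1$. The refined widths then telescope, and in the third step we choose a level by averaging.

\subsection{Coarse containers}

We need the following standard covering estimate, whose proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:cover}
For each $i\in I$ there are sets $T^-\subseteq V_{i-2}$ and $T^+\subseteq V_{i+2}$, each of size at most $6|V_i|\ln n/(\eta n)^2$, such that every $X\in V_i$ contains a member of $T^-$ and is contained in a member of $T^+$.
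\end{lemma}

\begin{lemma}\label{lem:coarse}
For each $i\in I$ there is a family $\cA_i$ of containers at level $i$, with
\[
|\cA_i|\le\exp\left(\frac{9\,b\ln n}{\eta^2n}|V_i|\right),
\]
such that every monotone $f$ is captured by a member of $\cA_i$ of width at most $\Delta_i(f)$.
\end{lemma}

\begin{proof}
For each $X\in V_i$ fix $X^-\in T^-$ and $X^+\in T^+$ with $X^-\subset X\subset X^+$. Given a monotone $f$ and a permutation $\sigma$ of $[n]$, define a container by
\[
C_{f,\sigma}(\sigma X)=[f(\sigma X^-),f(\sigma X^+)],\qquad X\in V_i.
\]
It captures $f$. If $\sigma$ is uniformly random, then $\sigma X^\pm$ is uniform on $V_{i\pm2}$ for each $X$, so the expected width is $\Delta_i(f)$. Hence some $\sigma$ gives width at most $\Delta_i(f)$.

Let $\cA_i$ consist of all the containers $C_{f,\sigma}$. Each is determined by $\sigma$ and by the values of $f$ on $\sigma T^-\cup\sigma T^+$. Therefore
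\[
\ln|\cA_i|\le n\ln n+m\ln2\cdot\frac{12\ln n}{\eta^2n^2}|V_i|
\le(2\eta^2+12\ln2)\frac{b\ln n}{\eta^2n}|V_i|,
\]
where we used $|V_i|\ge n^2$ and $b\ge1/2$. Finally, $2\eta^2+12\ln2<9$.
\end{proof}

\subsection{Separating consecutive levels}

A pair of maps $U\colon V_i\to Q_m$ and $L\colon V_{i+1}\to Q_m$ is an \emph{$i$-separator} for $f$ if
\begin{equation}\label{eq:separator}
f(X)\subseteq U(X)\ \text{ on } V_i,\qquad
L(Y)\subseteq f(Y)\ \text{ on } V_{i+1},\qquad
\avg Ui-\avg L{i+1}\le\eta\Delta_i(f).
\end{equation}
The restrictions of $f$ to $V_i$ and $V_{i+1}$ always form an $i$-separator. When $\Delta_i(f)$ is not too large, we can find one in a small family that does not depend on $f$. Put $K=4b/\eta$.

\begin{lemma}\label{lem:separator}
For each $i\in I$ there is a family $\cS_i$ of pairs $(U,L)$, with
\[
|\cS_i|\le\exp\left(\frac{9\,b\ln n}{\eta^3n}|V_i|\right),
\]
which contains an $i$-separator for every monotone $f$ with $\Delta_i(f)\le K$.
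\end{lemma}

\begin{proof}
We first define the family. Take a container $([L_0(X),U_0(X)])_{X\in V_i}$ in $\cA_i$ of width at most $K$, and let
\[
H=\{(X,j):X\in V_i,\ j\in U_0(X)\setminus L_0(X)\}.
\]
Thus $|H|\le K|V_i|$. For $F\subseteq H$ and $Y\in V_{i+1}$, put
\[
L_F(Y)=\bigcup_{X\lessdot Y}\big(L_0(X)\cup\{j:(X,j)\in F\}\big).
\]
Each $X\in V_i$ lies below $n-i$ sets $Y\in V_{i+1}$. Call $(X,j)\in H$ \emph{$F$-saturated} if at most $\eta(n-i)$ of these sets have $j\notin L_F(Y)$, and put
\[
U_F(X)=L_0(X)\cup\{j:(X,j)\in H\text{ is $F$-saturated}\}.
\]
Let $\cS_i$ consist of the pairs $(U_F,L_F)$, over all such containers and all $F\subseteq H$ of size at most
\[
S=\frac{2K|V_i|}{\eta^2n}=\frac{8b|V_i|}{\eta^3n}.
\]
Since $S\le K|V_i|$, each container admits at most $(eK|V_i|/S)^S=(e\eta^2n/2)^S\le n^S$ choices of $F$. Together with Lemma~\ref{lem:coarse} and $8+9\eta\le9$, this gives the bound on $|\cS_i|$.

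Now let $f$ be monotone, with $\Delta=\Delta_i(f)\le K$. Use a container from Lemma~\ref{lem:coarse} that captures $f$ and has width at most $\Delta$, so that $|H|\le\Delta|V_i|$. Start with $F=\emptyset$. As long as some $(X,j)\in H$ with $j\in f(X)$ is not $F$-saturated, add one such pair to $F$. An added pair stays saturated from then on, so the process stops. By monotonicity, $L_F(Y)\subseteq f(Y)$ at all times. At the end, every $j\in f(X)\setminus L_0(X)$ gives a saturated pair, so $f(X)\subseteq U_F(X)$.

To bound $|F|$, let $X\lessdot Y$ be a uniformly random edge between $V_i$ and $V_{i+1}$. Both endpoints are uniform on their levels. Since $L_0(X)\subseteq L_\emptyset(Y)\subseteq f(Y)$, we have
\[
\E|f(Y)\setminus L_\emptyset(Y)|\le\big(\avg f{i+1}-\avg fi\big)+\big(\avg fi-\avg{L_0}i\big)\le2\Delta.
\]
Each step of the process decreases $\sum_{Y\in V_{i+1}}|f(Y)\setminus L_F(Y)|$ by more than $\eta(n-i)$. Hence
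\[
|F|\le\frac{2\Delta|V_{i+1}|}{\eta(n-i)}=\frac{2\Delta|V_i|}{\eta(i+1)}\le S,
\]
and so $(U_F,L_F)\in\cS_i$.

It remains to check the last condition in~\eqref{eq:separator}. Since $L_0(X)\subseteq L_F(Y)$, every $j\in U_F(X)\setminus L_F(Y)$ comes from a saturated pair $(X,j)$. Given $X$, each such $j$ is missing from $L_F(Y)$ with probability at most $\eta$. Therefore
\[
\avg{U_F}i-\avg{L_F}{i+1}\le\E|U_F(X)\setminus L_F(Y)|\le\eta\frac{|H|}{|V_i|}\le\eta\Delta.\qedhere
\]
\end{proof}

\subsection{Choosing the level}

\begin{proof}[Proof of Lemma~\ref{lem:containers}]
Write $I=\{i_0,\dots,i_1\}$, and let $\cC_{i_0}=\emptyset$. For $i_0<i\le i_1$, take the second map $L$ of a pair in $\cS_{i-1}$ and the first map $U$ of a pair in $\cS_i$. Both are defined on $V_i$. We put $([L(X),U(X)])_{X\in V_i}$ in $\cC_i$ whenever $L(X)\subseteq U(X)$ for all $X$ and the width is at most $(1+10\eta)b$. Since $|V_{i-1}|\le|V_i|/\eta$, Lemma~\ref{lem:separator} gives
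\[
|\cC_i|\le\exp\left(\Big(1+\frac1\eta\Big)\frac{9\,b\ln n}{\eta^3n}|V_i|\right)
\le\exp\left(\frac{10\,b\ln n}{\eta^4n}|V_i|\right).
\]

Let $f$ be monotone, and call $i\in I$ \emph{good} if $\Delta_i(f)\le K$. By~\eqref{eq:sumDelta}, at most $\eta n$ indices in $I$ are not good. For every $i\in I$ choose an $i$-separator $(U_i,L_{i+1})$ for $f$. We take it from $\cS_i$ if $i$ is good, and use the restrictions of $f$ otherwise. For $i_0<i\le i_1$, the intervals $[L_i(X),U_i(X)]$ form a container that captures $f$, of width $w_i=\avg{U_i}i-\avg{L_i}i\ge0$. By~\eqref{eq:separator} and~\eqref{eq:sumDelta},
\begin{align*}
\sum_{i=i_0+1}^{i_1}w_i
&=\avg{U_{i_1}}{i_1}-\avg{L_{i_0+1}}{i_0+1}+\sum_{i=i_0+1}^{i_1-1}\big(\avg{U_i}i-\avg{L_{i+1}}{i+1}\big)\\
&\le m+4\eta m\le(1+4\eta)bn.
\end{align*}
The number of indices $i$ for which both $i-1$ and $i$ are good is at least
\[
|I|-1-2\eta n\ge(1-4\eta)n-2\ge(1-5\eta)n.
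\]
One of them therefore has
\[
w_i\le\frac{1+4\eta}{1-5\eta}\,b\le(1+10\eta)b,
\]
where we used $\eta\le1/50$. The container at this level belongs to $\cC_i$.
\end{proof}

\section{A fixed container}\label{sec:fixed}

To handle overlapping intervals we use the bounded differences inequality.

\begin{theorem}[McDiarmid~\cite{M}]\label{thm:mcdiarmid}
Let $Z$ be a function of at most $r$ independent random variables, and suppose that changing any one of them changes $Z$ by at most $1$. Then $\P(Z\ge\E Z+x)\le e^{-2x^2/r}$ for all $x>0$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
There are $2^{w|V_i|}$ ways to choose one set from each interval $C(X)$. If the chosen sets are distinct, then they all lie in $\cP(m,p)$ with probability $p^{|V_i|}$. This proves the first bound.

Now suppose that $w\le k-\gamma$, and let $G$ be the set of $X\in V_i$ for which $C(X)$ has dimension at most $k-1$. The other intervals have dimension at least $k$, so $k(|V_i|-|G|)\le w|V_i|$. Thus
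\[
|G|\ge\frac\gamma k|V_i|.
\]
For $X\in G$, the family $\{X\}\times C(X)$ misses $\cP(n+m,p)$ with probability at least $\delta$. These families are disjoint, so $\P(\mathcal E_C)\le(1-\delta)^{|G|}\le e^{-\delta|G|}$, which is the second bound.

Finally, let $Z$ be the largest number of elements $X\in G$ that can be assigned distinct sets $A_X\in C(X)\cap\cP(m,p)$. Then $Z$ is at most the number of $X\in G$ for which $C(X)$ meets $\cP(m,p)$, so $\E Z\le(1-\delta)|G|$. The variable $Z$ depends on the membership of at most $2^{k-1}|G|$ sets. Each set is assigned at most once, so adding or removing one changes $Z$ by at most $1$. On $\mathcal W_C$ we have $Z=|G|$, and Theorem~\ref{thm:mcdiarmid} gives
\[
\P(\mathcal W_C)\le\exp\left(-\frac{2\delta^2|G|^2}{2^{k-1}|G|}\right)
\le\exp\left(-\frac{\gamma\delta^2}{k2^k}|V_i|\right).\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:cover}}\label{app}

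Let $V'$ be $V_{i-2}$ or $V_{i+2}$, and join $Z\in V'$ to $X\in V_i$ when the two sets are comparable. Every $Z\in V'$ has the same degree $D$, namely $\binom{n-i+2}2$ or $\binom{i+2}2$. In both cases
\[
\frac{\eta^2n^2}2\le D\le\frac{n^2}2.
\]
Every $X\in V_i$ has degree $D'=D|V'|/|V_i|$.

Select each member of $V'$ independently with probability $q=\min\{1,(\ln D)/D'\}$. Then, for each $X\in V_i$ with no selected neighbour, add one of its neighbours. A given $X$ has no selected neighbour with probability $(1-q)^{D'}\le1/D$. The resulting set contains a neighbour of every $X\in V_i$, and its expected size is at most
\[
q|V'|+\frac{|V_i|}D\le\frac{1+\ln D}{D}|V_i|\le\frac{6\ln n}{\eta^2n^2}|V_i|.
\]
Some outcome is no larger than this, which proves the lemma. \qed

\end{document}
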